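\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\cv}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\CP}{\mb{CP}^2}
\newcommand{\CPb}{\overline{\mb{CP}}{}^2}
\newcommand{\D}{\mc D}
\newcommand{\Db}{\bar{\mc D}}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sign}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Einstein four-manifolds with torus symmetry]{Rigidity of Einstein four-manifolds with torus symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

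\begin{abstract}
We prove that a closed simply connected Einstein four-manifold with a two-torus of isometries, and with $b_+\leq1$ or $b_-\leq1$, is one of six known examples. In particular, every torus-invariant Einstein metric on $\mb S^4$, $\CP$, or $\mb S^2\times\mb S^2$ is standard. We then show that a compact simply connected axisymmetric static vacuum with positive cosmological constant is de~Sitter if it has one horizon, and is Schwarzschild--de~Sitter or Nariai if it has two. The first of these two statements is the axisymmetric case of the cosmic no-hair conjecture of Boucher, Gibbons, and Horowitz.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper has two aims: {\bf (i)} to classify the closed Einstein four-manifolds that are invariant under a two-torus and have $b_+\leq1$ or $b_-\leq1$, and {\bf (ii)} to classify the axisymmetric static vacua with positive cosmological constant that have at most two horizons. We impose no curvature condition in either problem. We begin with some background.

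Whether $\mb S^4$ and $\CP$ carry Einstein metrics other than the standard ones is an old question~\cite{Besse}. On $\mb S^5,\dots,\mb S^9$, B\"ohm~\cite{Bohm} found infinitely many, all highly symmetric. In dimension four, rigidity is known under hypotheses on the curvature~\cite{GL99,Wu21,LeB21} and in the presence of a compatible complex structure~\cite{LeB12}. For symmetry groups of cohomogeneity one, where the equations become ordinary differential equations, see~\cite{But21,Don25,Coh26}. A two-torus acts with cohomogeneity two and leaves a nonlinear elliptic system. The strongest earlier result we know in that setting is due to Liu~\cite{Liu23}: a closed simply connected torus-invariant Einstein four-manifold \emph{with nonnegative sectional curvature} is a symmetric space.

A parallel question arises in general relativity. Boucher, Gibbons, and Horowitz~\cite{BGH84} conjectured that the round hemisphere is the only compact simply connected static vacuum in dimension three with positive cosmological constant and connected horizon. The analogous statement is false in dimensions four through eight~\cite{GHP03}. See~\cite{Amb17} for partial results and~\cite[Section~9]{Far26} for a recent discussion. With two horizons, uniqueness of the Schwarzschild--de~Sitter solution has been proved under additional hypotheses on the static potential~\cite{BCM23}. Solutions with more horizons were found numerically in~\cite{DGSW23}; for recent constructions of static solutions, see~\cite{LR26,Many26}.

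Our strategy comes from the work of Isenberg, Knopf, Ma, and \v Se\v sum on shrinking Ricci solitons that are warped products over a surface~\cite[Section~3]{IKMS}. They write Hamilton's block decomposition of the curvature operator~\cite{Ham86} in a frame adapted to the base, so that it reduces to a few functions obeying exact equations. They first seek a sign for the base curvature, then divide the trace-free part of the curvature by it, and finally integrate by parts. We apply this scheme to the self-dual Weyl curvature of a torus fibration over a surface. None of the results of~\cite{IKMS} is used. The new feature is that the integration by parts produces a topological term, and that term forces the quotient to equal its maximum value.

\subsection{Summary of our main results}

In Section~\ref{Closed}, we prove the following classification.

\begin{theorem}\label{Main-1}
Let $(\mc M^4,g)$ be a closed simply connected Einstein manifold whose isometry group contains a two-torus. If $\min\{b_+(\mc M),b_-(\mc M)\}\leq1$, then up to scaling and isometry, $g$ is one of the following:
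\begin{enumerate}
\item the round metric on $\mb S^4$;
\item the Fubini--Study metric on $\CP$;
\item the product of two round metrics of equal radii on $\mb S^2\times\mb S^2$;
\item the Page metric~\cite{Page} on $\CP\#\CPb$;
\item the Chen--LeBrun--Weber metric~\cite{CLW} on $\CP\#2\CPb$;
\item the K\"ahler--Einstein metric~\cite{Siu,TY} on $\CP\#3\CPb$.
\end{enumerate}
\end{theorem}

All six metrics are torus-invariant, so the next statement follows at once.

\begin{corollary}
Up to scaling and isometry, each of the six manifolds above carries exactly one torus-invariant Einstein metric. There is no such metric on any other closed simply connected four-manifold with $b_2\leq3$, for instance on $\CP\#\CP$, nor on $\CP\#k\CPb$ with $k\geq4$.
\end{corollary}

The manifolds considered in~\cite{Liu23} have $b_2\leq2$ by~\cite{SY94}, so they all fall under Theorem~\ref{Main-1}. We do not know whether there are closed examples with both $b_+\geq2$ and $b_-\geq2$.
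\medskip

A \emph{static triple} $(\Sigma^3,\gamma,V)$ is a compact connected Riemannian manifold with nonempty boundary, together with a smooth function $V$ that is positive in the interior, vanishes on $\partial\Sigma$, and satisfies
\begin{equation}\label{static}
\cv^2V=V(\Rc[\gamma]-3\gamma),\qquad \Delta V=-3V.
\end{equation}
The components of $\partial\Sigma$ are its \emph{horizons}. In Section~\ref{Static}, we prove:

\begin{theorem}\label{Main-2}
Let $(\Sigma^3,\gamma,V)$ be a simply connected static triple that admits an effective isometric circle action.

If there is one horizon, then $(\Sigma,\gamma)$ is the unit hemisphere.

If there are two horizons, then up to a constant factor in $V$, the triple is either a Schwarzschild--de~Sitter solution,
\[
\gamma=V^{-2}\,dr^2+r^2g_{\mb S^2},\qquad V^2=1-r^2-\frac{2m}{r},\qquad 0<m<3^{-3/2},
\]
or the Nariai solution $\gamma=dr^2+\frac13g_{\mb S^2}$, $V=\sin(\sqrt3\,r)$.
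\end{theorem}

Both theorems rest on one identity. We state it for \emph{Einstein polygons}, which are defined in Section~\ref{Metrics}. This class contains the closed manifolds of Theorem~\ref{Main-1}, without any restriction on $b_\pm$, and it also allows cone angles along the axes of the action. The orbit space is a polygon $\mc B$, and $\rho$ is a constant multiple of the area of the orbits. The number $b$, defined in~\eqref{define b}, equals $b_+(\mc M)$ for a closed manifold.

\begin{theorem}\label{Main-3}
Consider an Einstein polygon, normalized by $\Rc=3g$, and let $\lambda_1\leq\lambda_2\leq\lambda_3$ be the eigenvalues of $W^+$. Then either $W^+\equiv0$, or else $\lambda_1<0$ on all of $\mc B$, including its boundary, and
\begin{equation}\label{Main Id}
\int_{\mc B}\frac{(\lambda_2-\lambda_1)(\lambda_3-\lambda_1)}{\lambda_1^2}\,\big(4+|\cv\log\rho|^2\big)\,dA=3\pi\,(b-1).
\end{equation}
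In particular, if $b\leq1$, then either $W^+\equiv0$, or else $b=1$ and $\lambda_1=\lambda_2<0$ everywhere.
\end{theorem}

Identity~\eqref{Main Id} is analogous to the flux identity for abelian vortices~\cite{JT80}. The maximum principle in Lemma~\ref{ratio bound} is related to the arguments of Wu~\cite{Wu21} and LeBrun~\cite{LeB21}, who assume that $\det W^+>0$.

\subsection{Outline of the paper}

In Section~\ref{Metrics}, we introduce Einstein polygons, record the first-order system satisfied by their Weyl curvature, and describe its boundary values.

In Section~\ref{Estimates}, we show that one component of $W^+$ has a sign, derive a divergence identity, and bound the remaining components by the first.

In Section~\ref{Integral}, we compute a winding number and prove Theorem~\ref{Main-3}.

Theorems~\ref{Main-1} and~\ref{Main-2} are deduced in Sections~\ref{Closed} and~\ref{Static}, respectively.

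Appendix~\ref{Basics} contains the moving frame computations.

\section{The metrics we study}\label{Metrics}

\begin{definition}\label{polygon}
Let $\mc B$ be a surface with $n\geq2$ corners that is homeomorphic to a closed disc, and let $\mc B^\circ$ be its interior. An \emph{Einstein polygon} is a metric
\begin{equation}\label{ansatz}
g=\check g+\sum_{a,c=1}^2H_{ac}\,d\phi^a\,d\phi^c
\end{equation}
on the oriented manifold $\mc B^\circ\times\mb R^2$ with the following properties.
\begin{enumerate}
\item The metric $\check g$ and the matrix $H$ are defined on $\mc B^\circ$, and $\Rc[g]=3g$.
\item Each point of $\partial\mc B$ has a neighborhood $\mc U$ and a lattice $\Lambda\subset\mb R^2$ such that $(\mc U\cap\mc B^\circ)\times\mb R^2/\Lambda$ is, equivariantly and isometrically, the union of the free orbits in a smooth Riemannian four-manifold with an isometric torus action and orbit space $\mc U$. We call this manifold a \emph{local model}.
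\item At a corner, the local model is equivariantly diffeomorphic to a neighborhood of the origin in $\mb C^2$. At any other boundary point, it is equivariantly diffeomorphic to a neighborhood of $\{0\}\times\{0\}\times\mb S^1$ in $\mb C\times\mb R\times\mb S^1$. In both cases the action is the standard one.
\end{enumerate}
\end{definition}

The lattice may vary from point to point. We write $K_a=\partial/\partial\phi^a$ and $\rho=\sqrt{\det H}$. Then $\rho$ is continuous on $\mc B$ and vanishes exactly on $\partial\mc B$.

In the local models, we use coordinates $(z_1,z_2)$ or $(z_1,x,\vartheta_2)$, with $z_j=r_je^{i\vartheta_j}$. The corresponding charts of $\mc B$ are $(r_1,r_2)$ and $(r_1,x)$. At a corner, we take $(z_1,z_2)$ to be positively oriented and $g$ to be Euclidean at the origin.

We fix a constant linear combination $K$ of $K_1$ and $K_2$ that does not vanish on any side of $\mc B$. At a corner, $K=k_1\partial_{\vartheta_1}+k_2\partial_{\vartheta_2}$ with $k_1k_2\neq0$. We define
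\begin{equation}\label{define b}
\epsilon:=\sgn(k_1k_2),\qquad \tau:=\sum_{\rm corners}\epsilon,\qquad b:=\frac{n+\tau}{2}-1.
\end{equation}

\subsection{Notational conventions}

The operators $\check\Delta$ and $\dv$ and the area form $dA$ are those of $\check g$. The Laplacian of $g$ is $\Delta$. We normalize the curvature operator to be the identity on the unit sphere, and we regard $W^+$ as a trace-free endomorphism of $\Lambda^+$.

Let $\mathbf r$ and $\mathbf t$ denote the unit vectors in the directions $\partial_{r_1}$ and $\partial_{\vartheta_1}$ of a local model. At a point of the axis $\{z_1=0\}$, invariance under rotation of $z_1$ forces the $z_1$-plane to be orthogonal to the axis, and forces $g$ to be a multiple of the Euclidean metric on that plane. So as one approaches a side, $\mathbf r$ becomes orthogonal to the orbits and normal to the side. It follows that $\check g$ extends continuously to $\mc B$ and that the sides meet at right angles.

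We orient $\mc B$ and choose a positive orthonormal frame $(e_1,e_2)$ for $\check g$ that is smooth on $\mc B^\circ$ and continuous on $\mc B$. We set $e_3=K/|K|$ and complete this to a positive orthonormal frame $(e_1,e_2,e_3,e_4)$ for $g$, with connection forms $\omega_{AB}=\lp\cv e_A,e_B\rp$. The forms $\omega_{12}$ and $\omega_{34}$ are one-forms on $\mc B^\circ$. We identify a vector field $Y_1e_1+Y_2e_2$ with the complex function $Y_1+iY_2$, so that multiplication by $i$ is rotation by a right angle.

To a complex function $h$ on $\mc B^\circ$ that has been assigned \emph{weight} $(j,k)$, we associate
\begin{gather*}
d_\omega h:=dh+i(j\omega_{12}+k\omega_{34})h,\\
\D h:=d_\omega h(e_1)+i\,d_\omega h(e_2),\qquad
\Db h:=d_\omega h(e_1)-i\,d_\omega h(e_2).
\end{gather*}
Weights add under multiplication and change sign under conjugation. Thus the Leibniz rule holds, and $\overline{\D h}=\Db\bar h$. A real function $h$ has weight $(0,0)$, and $\D h=\cv h$. A vector field $Y$ has weight $(1,0)$, and $\dv Y=\operatorname{Re}\Db Y$.

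\subsection{The curvature in an adapted frame}

We use the basis
\[
\sigma_1=e^1\wedge e^2+e^3\wedge e^4,\quad
\sigma_2=e^1\wedge e^3+e^4\wedge e^2,\quad
\sigma_3=e^1\wedge e^4+e^2\wedge e^3
\]
of $\Lambda^+$, write $W^+\sigma_j=\sum_kW_{jk}\sigma_k$, and define
\[
w:=W_{11},\qquad q:=\tfrac12(W_{22}-W_{33})+iW_{23},\qquad N:=\cv\log\rho,\qquad a_1:=\omega_{12}+\omega_{34}.
\]
The function $q$ has weight $(2,2)$. We also need a function $\zeta$ of weight $(1,2)$, defined in~\eqref{define zeta}, which is a component of the trace-free second fundamental form of the orbits. The following is proved in Appendix~\ref{Basics}.

\begin{lemma}\label{system}
On $\mc B^\circ$, one has $W_{12}=W_{13}=0$ and
\begin{subequations}
\begin{align}
|\zeta|^2&=|N|^2+4(1+w),\label{Gauss}\\
da_1&=-(1+w)\,dA,\label{curl a}\\
\check\Delta\log\rho&=-6-|N|^2,\label{rho eq}\\
\D\zeta&=-N\zeta-4q,\label{zeta eq}\\
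\D w&=-\tfrac32wN-q\bar\zeta,\label{w eq}\\
\Db q&=-\tfrac12\bar Nq-\tfrac34w\zeta.\label{q eq}
\end{align}
\end{subequations}
\end{lemma}

In particular, the eigenvalues of $W^+$ are $w$ and $-\frac w2\pm|q|$. Where $q=|q|e^{i\psi}\neq0$, the eigenvalue $-\frac w2+|q|$ has eigenvector
\begin{equation}\label{top}
\cos(\psi/2)\,\sigma_2+\sin(\psi/2)\,\sigma_3.
\end{equation}
The functions $w$ and $|q|$ play the roles of $\check R$ and $\sqrt h$ in~\cite{IKMS}.

\subsection{Behavior at the boundary}

We call a smooth function on $\mc B^\circ$ \emph{regular} if it extends smoothly to every local model. Examples are $\rho^2$, $\tr H$, and $|W^+|^2$. A regular function is locally a smooth function of $(r_1^2,r_2^2)$ or of $(r_1^2,x)$; see~\cite{Sch75}. Moreover, $\rho^2$ is a positive smooth multiple of $r_1^2r_2^2$ or of $r_1^2$, respectively. Consequently:
\begin{equation}\label{division}
\mbox{if $h$ is regular and vanishes on $\partial\mc B$, then $\rho^{-2}h$ is regular.}
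\end{equation}
For instance, $|\cv\rho|^2=\frac14\rho^{-2}|\cv\rho^2|^2$ is regular. On $\partial\mc B$, it vanishes only at the corners.

At a point of the axis $\{z_1=0\}$, we let $\varpi=\mathbf r\wedge\mathbf t+*(\mathbf r\wedge\mathbf t)$. This depends only on the oriented $z_1$-plane.

\begin{lemma}\label{boundary}
The functions $w$ and $|q|^2$ are regular. Over $\partial\mc B$, the operator $W^+$ equals $-2w$ on $\varpi$ and equals $w$ on $\varpi^\perp$. In particular, $|q|=\frac32|w|$ on $\partial\mc B$.
\end{lemma}

\begin{proof}
The form $\kappa=K_1^\flat\wedge K_2^\flat+*(K_1^\flat\wedge K_2^\flat)$ is smooth on each local model and equals $\pm\rho\sigma_1$. So $\rho^2w$ is a constant multiple of $\lp W^+\kappa,\kappa\rp$, which is regular and vanishes on $\partial\mc B$. By~\eqref{division}, $w$ is regular. The sum of the squares of the eigenvalues of $W^+$ is regular and equals $\frac32w^2+2|q|^2$, so $|q|^2$ is regular too.

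At a point of the axis, the rotations of $z_1$ act on $\Lambda^+$ as the full group of rotations about $\varpi$. They commute with $W^+$, which is therefore a multiple of the identity on $\varpi^\perp$. As one approaches the axis, $\sigma_1(\mathbf r,\mathbf t)\to0$, because $\mathbf t$ is tangent to the orbits and $\mathbf r$ becomes orthogonal to them. Thus $\sigma_1$ becomes orthogonal to $\varpi$, and the multiple is $w$. The rest follows from $\tr W^+=0$.
\end{proof}

\section{Estimates for the Weyl curvature}\label{Estimates}

\subsection{A scalar equation}

We define $\mc L:=\check\Delta+3\lp N,\cv\,\cdot\,\rp$.

\begin{lemma}
On $\mc B^\circ$, one has
\begin{align}
\check\Delta(\rho^{3/2}w)&=\tfrac34|\zeta|^2\rho^{3/2}w+4\rho^{3/2}|q|^2,\label{master}\\
\mc Lw&=12w+3w^2+4|q|^2.\label{master 2}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{w eq}, $\cv(\rho^{3/2}w)=-\rho^{3/2}q\bar\zeta$. By~\eqref{q eq} and the conjugate of~\eqref{zeta eq},
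\[
\Db(q\bar\zeta)=-\tfrac32\bar Nq\bar\zeta-\tfrac34w|\zeta|^2-4|q|^2.
\]
Since $\Db\rho^{3/2}=\frac32\bar N\rho^{3/2}$, this gives~\eqref{master}. By~\eqref{rho eq},
\[
\rho^{-3/2}\check\Delta(\rho^{3/2}w)=\mc Lw+\big(\tfrac34|N|^2-9\big)w.
\]
So~\eqref{master 2} follows from~\eqref{master} and~\eqref{Gauss}.
\end{proof}

\subsection{The sign of $w$}

\begin{lemma}\label{sign}
Either $W^+\equiv0$, or $w<0$ on all of $\mc B$, including its sides and corners.
\end{lemma}

\begin{proof}
The function $\rho^{3/2}w$ is continuous on $\mc B$ and vanishes on $\partial\mc B$. By~\eqref{master}, it is a subsolution for the operator $\check\Delta-\frac34|\zeta|^2$. The strong maximum principle shows that either $w\equiv0$ or $w<0$ on $\mc B^\circ$. In the first case, \eqref{master} gives $q\equiv0$, so $W^+\equiv0$.

In the second case, we set $u=-w$. Then $\mc Lu\leq12u$ by~\eqref{master 2}. To show that $u>0$ on $\partial\mc B$, we construct a barrier. If $h$ is regular, then so is
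\[
\mc Lh=\Delta h+\rho^{-2}\lp\cv\rho^2,\cv h\rp,
\]
by~\eqref{division}. From~\eqref{rho eq}, we have $\mc L\rho^k=k\rho^k\big((k+2)|N|^2-6\big)$, and so
\[
\mc L\rho^2=8|\cv\rho|^2-12\rho^2,\qquad \mc L\rho^{-2}=12\rho^{-2}.
\]
Thus $\mc L\rho^2$ is nonnegative on $\partial\mc B$ and is positive there except at the corners. Near a corner, $\tr H=c_1r_1^2+c_2r_2^2+O(|z|^4)$ with $c_1,c_2>0$. So $\mc L(\tr H)=8(c_1+c_2)>0$ at the corner. Hence there are positive constants $C_1,C_2,\ve$ such that $\chi:=C_1\tr H+C_2\rho^2$ satisfies $\mc L\chi\geq12$ on $\{\rho\leq\ve\}$. On that set, $\mc Le^\chi\geq12e^\chi$.

We choose $c>0$ so that $u\geq ce^\chi$ on the compact set $\{\rho=\ve\}$. For each $\delta>0$, the function
\[
v:=u-ce^\chi+\delta\rho^{-2}
\]
satisfies $\mc Lv\leq12v$ on $\{0<\rho<\ve\}$. It is positive where $\rho=\ve$ and tends to $+\infty$ as $\rho\to0$. At a negative minimum, we would have $0\leq\mc Lv\leq12v<0$. So $v\geq0$. Letting $\delta\to0$ yields $u\geq ce^\chi$ on $\{\rho\leq\ve\}$.
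\end{proof}

\subsection{A divergence identity}

For the rest of this section and in Section~\ref{Integral}, we assume that $W^+\not\equiv0$. We define
\[
u:=-w>0,\qquad p:=\frac{2q}{3u},\qquad s:=|p|^2.
\]
By Lemmas~\ref{boundary} and~\ref{sign}, the function $s$ is regular, and $s=1$ on $\partial\mc B$.

The function $P:=p\bar\zeta$ has weight $(1,0)$, so we regard it as a vector field. We let $A_1$ be the vector field dual to $a_1$, and we set
\[
X:=2iA_1+N-P.
\]
This field is smooth on all of $\mc B^\circ$, including the zeros of $q$.

\begin{lemma}\label{identity}
On $\mc B^\circ$, one has
\begin{align}
P&=N+\tfrac23\cv\log u,\label{P formula}\\
\dv P&=\tfrac12(1-3s)|\zeta|^2-6us,\label{div P}\\
\dv X&=-\tfrac32(1-s)\big(4+|N|^2\big).\label{div X}
\end{align}
Wherever $q=|q|e^{i\psi}\neq0$, one also has
\begin{equation}\label{X formula}
X+i\cv\psi=\frac{\cv s-(1-s)P}{2s}.
\end{equation}
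\end{lemma}

\begin{proof}
Equation~\eqref{w eq} says that $\cv u=\frac32u(P-N)$, which is~\eqref{P formula}. Combining this with~\eqref{q eq} and $p\bar P=s\zeta$, we get
\begin{equation}\label{p eq}
\Db p=-\tfrac12\bar Np+\tfrac12\zeta-\tfrac32p(\bar P-\bar N)=\bar Np+\tfrac12(1-3s)\zeta.
\end{equation}
By~\eqref{zeta eq}, $\Db\bar\zeta=-\bar N\bar\zeta-4\bar q$. Hence $\Db(p\bar\zeta)=\frac12(1-3s)|\zeta|^2-4p\bar q$. This is~\eqref{div P}, because $4p\bar q=6us$.

By~\eqref{curl a}, $\dv(iA_1)=-da_1(e_1,e_2)=1-u$. Together with~\eqref{rho eq} and~\eqref{div P}, this gives
\[
\dv X=2(1-u)-6-|N|^2-\tfrac12(1-3s)|\zeta|^2+6us.
\]
Substituting $|\zeta|^2=|N|^2+4-4u$ from~\eqref{Gauss} yields~\eqref{div X}.

Where $p\neq0$, we have $d_\omega p=p\big(\frac{ds}{2s}+i(d\psi+2a_1)\big)$. So dividing~\eqref{p eq} by $p$ and conjugating, we find that
\[
\frac{\cv s}{2s}-i(\cv\psi+2A_1)=N+\frac{1-3s}{2s}\,P.
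\]
This rearranges to~\eqref{X formula}.
\end{proof}

\subsection{A bound for the quotient}

\begin{lemma}\label{ratio bound}
One has $s\leq1$ on $\mc B$. Consequently, $\lambda_1=w$ and
\begin{equation}\label{s eigen}
1-s=\frac{4(\lambda_2-\lambda_1)(\lambda_3-\lambda_1)}{9\lambda_1^2}.
\end{equation}
\end{lemma}

\begin{proof}
If not, then $s$ attains a maximum greater than $1$ at a point of $\mc B^\circ$. Near that point, $\psi$ is smooth and $\dv(i\cv\psi)=0$. We take the divergence of~\eqref{X formula} and use~\eqref{div P}, \eqref{div X}, and $\cv s=0$ to obtain
\[
\frac{\check\Delta s}{2s}=\dv X+\frac{1-s}{2s}\dv P
=(s-1)\Big\{\frac32\big(4+|N|^2\big)+\frac{3s-1}{4s}|\zeta|^2+3u\Big\}>0.
\]
This is impossible at a maximum. So $|q|\leq\frac32u$, which means that $w\leq-\frac w2-|q|$. Finally, $(\lambda_2-\lambda_1)(\lambda_3-\lambda_1)=\frac94u^2-|q|^2$, which is~\eqref{s eigen}.
\end{proof}

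\section{The integral identity}\label{Integral}

Because $s=1$ on $\partial\mc B$, the function $q$ has no zeros in a collar of the boundary. We now compute its winding number there.

\begin{lemma}\label{winding}
If $\Gamma\subset\mc B^\circ$ is a positively oriented simple closed curve that goes once around this collar, then $\int_\Gamma d\psi=2\pi(1-b)$.
\end{lemma}

\begin{proof}
Near the axes, the largest eigenvalue of $W^+$ is simple, so its eigenline is continuous on each local model. On the axes, it is spanned by $\varpi$, by Lemmas~\ref{boundary} and~\ref{sign}. For any angles $\alpha$ and $\beta$, the self-dual part of
\[
(\cos\alpha\,e^1+\sin\alpha\,e^2)\wedge(\cos\beta\,e^3+\sin\beta\,e^4)
\]
is $\frac12\big(\cos(\alpha+\beta)\,\sigma_2+\sin(\alpha+\beta)\,\sigma_3\big)$. Let $\alpha$ be the angle of the projection of $\mathbf r$ in the frame $(e_1,e_2)$, and let $\beta$ be the angle of $\mathbf t$ in the frame $(e_3,e_4)$. Comparing with~\eqref{top}, we see that
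\begin{equation}\label{angle}
\psi-2(\alpha+\beta)\to0\pmod{2\pi}\qquad\mbox{as one approaches }\partial\mc B.
\end{equation}

The integral is unchanged if we deform $\Gamma$ within the collar. So we may let $\Gamma$ follow the sides closely and pass each corner along a small quarter circle. We compute the change in $\alpha+\beta$ in the limit where $\Gamma$ is first pushed onto the sides and the quarter circles are then shrunk.
\smallskip

\underline{Sides}: Along a side, $K$ is nonzero and tangent to the axis, while $\mathbf t$ is normal to the axis. So $\beta\equiv\frac\pi2\pmod\pi$ is constant. The angle $\alpha$ is that of the inward normal. There are $n$ corners, each with exterior angle $\frac\pi2$. By the theorem of turning tangents, the total change in $\alpha$ along all the sides is $2\pi-\frac{n\pi}2$.
\smallskip

\underline{Corners}: Exchanging $z_1$ and $z_2$ preserves the orientation of $\mb C^2$. So we may assume that $(\partial_{r_1},\partial_{r_2})$ is a positive basis on $\mc B$. Then $(\partial_{\vartheta_2},\partial_{\vartheta_1})$ has the same orientation as $(e_3,e_4)$, and the quarter circle runs from $\{r_1=0\}$ to $\{r_2=0\}$. In the limit, $\alpha$ is constant along it. In the frame obtained by normalizing $(\partial_{\vartheta_2},\partial_{\vartheta_1})$, the vector $K$ has components $(k_2r_2,k_1r_1)$ to leading order. So $e_3$ turns through the angle $\epsilon\frac\pi2$ relative to that frame. Since $\mathbf t$ is the second vector of that frame, $\beta$ changes by $-\epsilon\frac\pi2$.
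\smallskip

Adding these contributions and using~\eqref{angle} and~\eqref{define b}, we get
\[
\int_\Gamma d\psi=2\Big(2\pi-\frac{n\pi}2-\frac{\tau\pi}2\Big)=2\pi(1-b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main-3}]
Suppose that $W^+\not\equiv0$. By Lemmas~\ref{sign} and~\ref{ratio bound}, $\lambda_1=w<0$ on $\mc B$.

By~\eqref{division}, we have $1-s=\rho^2h$ with $h$ regular. Because $|\cv\rho|$ and $|\cv\log u|$ are bounded, it follows from~\eqref{P formula} and~\eqref{X formula} that
\[
|X+i\cv\psi|\leq C\rho\qquad\mbox{near }\partial\mc B.
\]
It also follows that $(1-s)(4+|N|^2)$ is bounded.

We exhaust $\mc B^\circ$ by discs $\mc B_j$ whose boundaries $\Gamma_j$ have bounded length. Let $\nu$ be the outward unit normal of $\Gamma_j$, so that $i\nu$ is the positive unit tangent. By~\eqref{div X} and Lemma~\ref{winding}, as $j\to\infty$,
\begin{align*}
\frac32\int_{\mc B_j}(1-s)\big(4+|N|^2\big)\,dA
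&=-\int_{\Gamma_j}\lp X,\nu\rp
=\int_{\Gamma_j}\lp i\cv\psi,\nu\rp+o(1)\\
&=-\int_{\Gamma_j}d\psi+o(1)=2\pi(b-1)+o(1).
\end{align*}
In view of~\eqref{s eigen}, the limit of this equation is~\eqref{Main Id}. The integrand is nonnegative, so $b\geq1$. If $b=1$, the integrand vanishes identically, and hence $\lambda_1=\lambda_2$.
\end{proof}

\section{Closed Einstein four-manifolds}\label{Closed}

In this section and the next, we use two classical results.
\medskip

{\bf (A)} \cite[Theorem~7.1.1]{Wald} If $K_1$ and $K_2$ are commuting Killing fields on a connected Einstein four-manifold, then the functions $*(K_1^\flat\wedge K_2^\flat\wedge dK_a^\flat)$ are constant. So if $K_1\wedge K_2$ vanishes somewhere, then the planes orthogonal to $K_1$ and $K_2$ are integrable wherever $K_1\wedge K_2\neq0$. This holds in any signature.
\medskip

{\bf (B)} \cite[Proposition~5]{Der83} Suppose that an oriented Einstein four-manifold has $W^+$ with eigenvalues $(2u,-u,-u)$, where $u>0$. Then the eigenline of the simple eigenvalue is parallel for $\tilde g=u^{2/3}g$. So $\tilde g$ is K\"ahler, on the manifold or on a double cover. The same holds for $W^-$.
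\medskip

\begin{lemma}\label{closed polygon}
Let $(\mc M^4,g)$ be a closed, oriented, simply connected Einstein manifold with an effective isometric action of a two-torus. After scaling, it defines an Einstein polygon with $b=b_+(\mc M)$.
\end{lemma}

\begin{proof}
If the Einstein constant were nonpositive, then by Bochner's theorem the Killing fields would be parallel, contradicting $b_1(\mc M)=0$. So we may assume that $\Rc=3g$.

By Orlik and Raymond~\cite{OR70}, the orbit space is a disc $\mc B$, and the action is free over its interior. The boundary consists of arcs with circle isotropy, separated by $n=\chi(\mc M)\geq2$ fixed points. The slice theorem provides the local models. By {\bf (A)}, the planes orthogonal to the orbits form a flat connection over $\mc B^\circ$. Since $\mc B^\circ$ is simply connected, the metric has the form~\eqref{ansatz}.

We choose $K$ to generate a circle action. Its fixed points are the corners. For a circle action with isolated fixed points, the $G$-signature theorem~\cite{AS68} says that the signature is the sum of the signs of the products of the weights. So $\tau=b_+-b_-$. Because $n=2+b_++b_-$, we get $b=b_+$.
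\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main-1}]
We orient $\mc M$ so that $b_+\leq1$, and we apply Lemma~\ref{closed polygon} and Theorem~\ref{Main-3}.

Suppose first that $W^+\equiv0$. By Hitchin's theorem~\cite[Theorem~13.30]{Besse}, a closed half conformally flat Einstein four-manifold with positive scalar curvature is the round $\mb S^4$ or the Fubini--Study $\CP$. These are cases (1) and (2).

Otherwise, $W^+$ has eigenvalues $(2u,-u,-u)$ with $u>0$ on all of $\mc M$. By {\bf (B)} and simple connectivity, $g$ is Hermitian with respect to a complex structure on $\mc M$. LeBrun~\cite[Theorem~A]{LeB12} proved that a Hermitian Einstein metric on a compact complex surface is K\"ahler--Einstein, or else is a multiple of the Page metric or of the Chen--LeBrun--Weber metric. The last two alternatives are cases (4) and (5).

If $g$ is K\"ahler--Einstein, then $\mc M$ is a del Pezzo surface, and the torus acts holomorphically. So $\mc M$ is $\mb{CP}^1\times\mb{CP}^1$ or the blow-up of $\CP$ in at most three points in general position, since the other del Pezzo surfaces have finite automorphism groups. Matsushima's theorem excludes the blow-ups in one and two points~\cite[Chapter~11]{Besse}. On the remaining three surfaces, the K\"ahler--Einstein metric is unique up to scaling and automorphism~\cite{BM87}. These are cases (2), (3), and (6).
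\end{proof}

\section{Axisymmetric static metrics}\label{Static}

Let $(\Sigma,\gamma,V)$ be a static triple. Equations~\eqref{static} say that
\[
g:=\gamma+V^2dt^2
\]
satisfies $\Rc[g]=3g$ over the interior of $\Sigma$. On each horizon, $|\cv V|$ is a positive constant $\kappa$. If $t$ is given period $2\pi/\kappa$, then $g$ extends smoothly across that horizon~\cite{Chr05}. (In Gaussian coordinates $\gamma=dr^2+\gamma_r$, the equations force the Taylor series of $\gamma_r$ to be even in $r$ and that of $V$ to be odd.) Different horizons may have different values of $\kappa$. This is why we allowed the lattice in Definition~\ref{polygon} to vary.

Let $f_0=V^{-1}\partial_t$, and let $(f_1,f_2,f_3)$ be an orthonormal frame that diagonalizes $\Rc[\gamma]$ at a point, with eigenvalues $\mu_j$. The curvature operator of $g$ is diagonal in the resulting basis of two-forms. By~\eqref{static}, the plane $f_0\wedge f_j$ and its orthogonal complement have sectional curvature $3-\mu_j$. Hence
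\begin{equation}\label{static Weyl}
W^\pm\big(f_0\wedge f_j\pm*(f_0\wedge f_j)\big)=(2-\mu_j)\big(f_0\wedge f_j\pm*(f_0\wedge f_j)\big).
\end{equation}

\begin{lemma}\label{static polygon}
If $\Sigma$ is simply connected, has $\ell$ horizons, and admits an effective isometric circle action, then $g$ defines an Einstein polygon with $b=\ell-1$.
\end{lemma}

\begin{proof}
The function $V$ is invariant under the action, because it is a first Dirichlet eigenfunction. Since $\Sigma$ is simply connected, each horizon is a two-sphere, on which the circle acts by rotation with two fixed points. Capping off the horizons with balls gives a closed simply connected three-manifold carrying a circle action with fixed points. By Raymond's classification~\cite{Ray68}, this action is equivalent to the rotation of $\mb S^3$ about a great circle. So $\mc B=\Sigma/\mb S^1$ is a disc with $n=2\ell$ corners, over whose interior the action is free. Its sides correspond alternately to horizons and to arcs of fixed points.

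Let $\partial_\phi$ generate the circle action. By {\bf (A)}, applied to $\partial_t$ and $\partial_\phi$, the metric has the form~\eqref{ansatz}. The local models are obtained by giving $t$ the period $2\pi/\kappa$ near a horizon, and any period elsewhere.

We take $K=\partial_t+\partial_\phi$. At the two corners on a given horizon, we may use $z_1=re^{i\kappa t}$ and take $z_2$ to be a suitably oriented coordinate on the horizon. Then $k_1=\kappa$ at both corners. The two values of $k_2$ have opposite signs, because a rotation of an oriented sphere has opposite weights at its poles. So $\tau=0$ and $b=\ell-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main-2}]
Suppose first that $W^+\equiv0$. By~\eqref{static Weyl}, $\Rc[\gamma]=2\gamma$. So $\cv^2V=-V\gamma$ with $V=0$ on $\partial\Sigma$, and $\Sigma$ is the unit hemisphere by the Obata--Reilly theorem~\cite{Rei77}. In particular, $\ell=1$. Conversely, if $\ell=1$, then $W^+\equiv0$ by Lemma~\ref{static polygon} and Theorem~\ref{Main-3}. This proves the first statement.
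\smallskip

Now suppose that $\ell=2$. Then $W^+\not\equiv0$ and $b=1$. By Theorem~\ref{Main-3} and~\eqref{static Weyl}, both $W^+$ and $W^-$ have eigenvalues $(2u,-u,-u)$, where $u$ is smooth and positive on all of $\Sigma$. Let $L=\mb Rf_1$ be the eigenline of the simple eigenvalue of $\Rc[\gamma]$. By Lemma~\ref{boundary}, $L$ is normal to $\partial\Sigma$.

We set $\eta=u^{1/3}$ and $\tilde g=\eta^2g$. Applying {\bf (B)} to both $W^+$ and $W^-$ shows that the plane field spanned by $f_0$ and $f_1$ is parallel for $\tilde g$. The slices $\{t={\rm const}\}$ are totally geodesic, so $L$ is parallel for $\eta^2\gamma$. Since $\Sigma$ is simply connected, $L$ is spanned by the gradient of a function $x$ with $\cv^2x=0$ and $|\cv x|=1$ in the metric $\eta^2\gamma$. This function is constant on each horizon. Hence $(\Sigma,\eta^2\gamma)$ is the product of an interval and a smooth two-sphere $(S,h)$. Moreover, the $\tilde g$-gradient of $\eta V$ lies in $L$, because the plane field is parallel along $\partial_t$. Thus
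\[
\tilde g=\big(dx^2+f(x)^2dt^2\big)+h,\qquad f=\eta V.
\]

Let $k(x)$ and $k_h$ be the Gauss curvatures of the two factors. For a K\"ahler surface, the simple eigenvalue of $W^+$ is one sixth of the scalar curvature. For $\tilde g$, that eigenvalue is $2u\eta^{-2}=2\eta$. Therefore
\begin{equation}\label{eta}
6\eta=k(x)+k_h.
\end{equation}
Because $\eta^{-2}\tilde g$ is Einstein, the tensor $\Rc[\tilde g]+2\eta^{-1}\tilde\cv^2\eta$ is a pointwise multiple of $\tilde g$. Restricting to $S$ and using~\eqref{eta}, we see that the Hessian of $k_h$ is a pointwise multiple of $h$. So $\cv k_h$ is a conformal vector field on $S$. The Kazdan--Warner identity~\cite{BE87} states that $\int_S\lp\cv k_h,Y\rp=0$ for every conformal vector field $Y$. Taking $Y=\cv k_h$ shows that $k_h$ is constant.

Thus $h$ is round, and by~\eqref{eta}, $\eta$ and $V$ depend only on $x$. We may therefore write $\gamma=dy^2+r(y)^2g_{\mb S^2}$ and $V=V(y)$. We finish with Birkhoff's argument. Equating the Ricci curvatures of $g$ in the directions $\partial_y$ and $\partial_t$ gives $r''V=r'V'$, so $r'/V$ is constant. If this constant is zero, then~\eqref{static} gives $r^2=\frac13$ and $V''=-3V$, which is the Nariai solution. Otherwise, we may assume that $V=r'$. The condition that $\gamma$ has scalar curvature $6$ then integrates to $(r')^2=1-r^2-2m/r$. The right-hand side is positive between two positive zeros, which forces $0<m<3^{-3/2}$.
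\end{proof}

\begin{remark}
The smoothness of the rotation axis enters the two-horizon case through the Kazdan--Warner identity. If a cone angle is allowed along the axis, then Theorem~\ref{Main-3} still applies, but the de~Sitter C-metrics also occur.
\end{remark}

\appendix

\section{Geometric basics}\label{Basics}

Here we prove Lemma~\ref{system}. We write $e^{AB}=e^A\wedge e^B$ and set
\[
\theta:=e^1+ie^2,\qquad\vp:=e^3+ie^4,\qquad\sigma:=\sigma_2+i\sigma_3=\theta\wedge\vp.
\]
Then $\theta\wedge\bar\theta=-2ie^{12}$ and $\vp\wedge\bar\vp=-2ie^{34}$. For any weighted function $h$, we have $d_\omega h=\frac12(\Db h\,\theta+\D h\,\bar\theta)$. In particular, $d\log\rho=\frac12(\bar N\theta+N\bar\theta)$.

\subsection{Connections}

The surfaces $\mc B^\circ\times\{\phi\}$ are totally geodesic. The orbits are flat, and $e_3,e_4$ are parallel in the induced metric of each orbit. It follows that $\omega_{12}$ and $\omega_{34}$ are one-forms on $\mc B^\circ$. It also follows that for $j\in\{1,2\}$, the forms $\omega_{j3}$ and $\omega_{j4}$ are combinations of $e^3$ and $e^4$, whose coefficients form a symmetric matrix with trace $e_j(\log\rho)$. So there are complex functions $\xi_1,\xi_2$ such that
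\[
\omega_{j3}+i\omega_{j4}=\tfrac12e_j(\log\rho)\,\vp+\xi_j\bar\vp.
\]
We define
\begin{equation}\label{define zeta}
\zeta:=2(\xi_1+i\xi_2),\qquad\xi:=\xi_1e^1+\xi_2e^2.
\end{equation}
The coefficient of $\bar\theta$ in $\xi$ is $\frac14\zeta$. The structure equations $de^A=\sum_B\omega_{AB}\wedge e^B$ give
\begin{equation}\label{d phi}
d\vp=\big(\tfrac12d\log\rho-i\omega_{34}\big)\wedge\vp+\xi\wedge\bar\vp.
\end{equation}

The induced connection on $\Lambda^+$ is $\cv\sigma_j=a_l\otimes\sigma_k-a_k\otimes\sigma_l$, for $(j,k,l)$ a cyclic permutation of $(1,2,3)$, where
\[
a_1=\omega_{12}+\omega_{34},\qquad a_2=\omega_{13}+\omega_{42},\qquad a_3=\omega_{14}+\omega_{23}.
\]
Setting $a:=a_2+ia_3$, we obtain
\begin{equation}\label{a formula}
a=\tfrac12(N\vp+\zeta\bar\vp),\qquad d\sigma=-ia_1\wedge\sigma+ia\wedge\sigma_1.
\end{equation}

\subsection{Curvatures}

Because $\Rc=3g$, the curvature of $\Lambda^+$ is given by
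\[
F_j:=da_j+a_k\wedge a_l=-\sigma_j-W^+\sigma_j.
\]
By~\eqref{a formula},
\[
F_1=da_1+\tfrac i2a\wedge\bar a=da_1+\tfrac14\big(|N|^2-|\zeta|^2\big)e^{34}.
\]
Since $da_1$ is a multiple of $e^{12}$, this shows that $W_{12}=W_{13}=0$. Thus $F_1=-(1+w)\sigma_1$, which gives~\eqref{Gauss} and~\eqref{curl a}.

The form $F:=F_2+iF_3=da+ia_1\wedge a$ satisfies
\begin{equation}\label{F formula}
F=-\big(1-\tfrac w2\big)\sigma-q\bar\sigma.
\end{equation}
On the other hand, \eqref{d phi} and~\eqref{a formula} give
\[
2F=\big(d_\omega N+\tfrac12N\,d\log\rho+\zeta\bar\xi\big)\wedge\vp
+\big(d_\omega\zeta+\tfrac12\zeta\,d\log\rho+N\xi\big)\wedge\bar\vp.
\]
We have $\Db N=\check\Delta\log\rho$, because $N$ is a gradient. Comparing the coefficients of $\theta\wedge\vp$ and of $\bar\theta\wedge\bar\vp$ in the two expressions for $2F$, we find that
\[
\tfrac12\check\Delta\log\rho+\tfrac14|N|^2+\tfrac14|\zeta|^2=w-2,\qquad
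\tfrac12\D\zeta+\tfrac12N\zeta=-2q.
\]
The first equation and~\eqref{Gauss} give~\eqref{rho eq}. The second is~\eqref{zeta eq}.

\subsection{The Bianchi identity}

Differentiating $F=da+ia_1\wedge a$ gives $dF+ia_1\wedge F=ia\wedge F_1$. We substitute~\eqref{F formula} and $F_1=-(1+w)\sigma_1$, and use the formula for $d\sigma$ in~\eqref{a formula}. The result is
\[
\tfrac12dw\wedge\sigma-d_\omega q\wedge\bar\sigma+i\big(\tfrac32wa+q\bar a\big)\wedge\sigma_1=0.
\]
Now $dw\wedge\theta=i\,\D w\,e^{12}$, $d_\omega q\wedge\bar\theta=-i\,\Db q\,e^{12}$, and $a\wedge e^{34}=0$. So the last equation is equivalent to
\[
\big(\D w+\tfrac32wN+q\bar\zeta\big)\vp+\big(2\Db q+\tfrac32w\zeta+q\bar N\big)\bar\vp=0.
\]
The two coefficients are~\eqref{w eq} and~\eqref{q eq}. This completes the proof of Lemma~\ref{system}.

\end{document}
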